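\documentclass{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\phi}{\varphi}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\cone}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\title[Closed Ricci Flows through Conical Singularities]{Closed Ricci Flows through Conical Singularities and Their Nonuniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a compact space with finitely many conical singularities, each of whose cones is the asymptotic cone of a gradient shrinking Ricci soliton. We show that, after an arbitrarily small change of metric, this space is the singular time slice of a closed Ricci flow with singularities modeled on those solitons. Every choice of gradient expanding solitons asymptotic to the same cones then models a smooth closed continuation of the flow. The solitons need not be stable, symmetric, or K\"ahler. As an application, for $5\le n\le 9$ we find a Ricci flow on $S^n$ with uncountably many non-isometric continuations past its first singular time, on manifolds of different topological types.
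\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a closed manifold, a solution of the Ricci flow
$$\partial_t g=-2Rc$$
is determined by its initial metric until the curvature becomes unbounded. Solitons give the simplest picture of what may happen at that time and afterwards. A shrinking soliton that is asymptotic to a cone flows into the cone as $t\nearrow0$, and an expanding soliton asymptotic to the same cone flows out of it for $t>0$. The first such pair appeared in \cite{FIK03}. Angenent and Knopf \cite{AK22} found, in dimensions $5\le n\le9$, shrinkers that can be followed by any given finite number of different expanders. In dimension three, by contrast, the flow through singularities is unique \cite{KL17,BK22}.

These solitons are noncompact, so one has to ask whether their behavior occurs on closed manifolds. Stolarski \cite[Theorem 1.1]{Sto22} proved that every asymptotically conical shrinker models a type I singularity of a closed Ricci flow. That theorem stops at the singular time, and \cite{Sto22} leaves open whether closed flows can continue in more than one way. In this article, we strengthen the theorem so that it prescribes several different singularities, the singular time slice up to a small error, and the flow after the singular time. We then settle the nonuniqueness question in dimensions $n\ge5$.

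We need two definitions. Our conventions for solitons are in Section \ref{Sect Prelim}. Shrinkers have sign $\sigma=-1$, expanders have sign $\sigma=+1$, and $\ol g(t)$, $\sigma t>0$, is the self-similar flow of a soliton $(M,\ol g,f)$. The cone over a closed, possibly disconnected, manifold $(\Sigma,g_\Sigma)$ is $\cone(\Sigma)=(0,\infty)\times\Sigma$ with the metric $g_\cone=dr^2+r^2g_\Sigma$.

\begin{definition}\label{Defn Conifold}
Let $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_N$ and $\nu>0$. A \emph{conifold of order $\nu$} is a Riemannian manifold $(X^n,g_X)$ with a smooth function $r:X\to(0,5]$ such that $\{r\ge1\}$ is compact, $\{r<4\}$ is identified with $(0,4)\times\Sigma$ with $r$ as first coordinate, and
$$|\nabla^k(g_X-g_\cone)|_{g_\cone}\le C_kr^{\nu-k}\qquad\text{on }\{r\le1\},\text{ for all }k\ge0.$$
We let $\ol X$ be the compact length space obtained by adding one vertex to each $(0,4)\times\Sigma_i$, and we assume that $\ol X$ is connected.
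\end{definition}

\begin{definition}\label{Defn Resolves}
For $1\le i\le N$, let $(M_i,\ol g_i,f_i)$ be a soliton of sign $\sigma$ asymptotic to $\cone(\Sigma_i)$. A smooth Ricci flow $G(t)$, $0<\sigma t\le T$, on a closed manifold $\cl M$ \emph{resolves $(X,g_X)$ by $M_1,\dots,M_N$ at rate $\mu>0$} if the following hold.
\begin{enumerate}
\item There is an open embedding $\iota:X\to\cl M$ such that $\iota^*G(t)$ extends smoothly to $t=0$ with value $g_X$. Also, $(\cl M,G(t))\to\ol X$ in the Gromov--Hausdorff sense as $t\to0$.
\item There are disjoint open sets $U_i\subset\cl M$ and smooth families of open embeddings $\Phi_{i,t}:U_i\to M_i$ whose images contain any given compact set once $|t|$ is small. In every $C^k$ norm on every compact subset of $M_i$,
$$|t|^{-1}(\Phi_{i,t}^{-1})^*G(t)=\ol g_i+O(|t|^{\mu/2}).$$
\item As $\ell\searrow0$, the rescaled flows $\ell^{-2}(\Phi_{i,\sigma\ell^2}^{-1})^*G(\ell^2t)$ converge to $\ol g_i(t)$ smoothly on compact subsets of $M_i\times\{\sigma t>0\}$.
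\item $|Rm|\le C/|t|$ on $\cl M$, and $|Rm|\le C$ outside $U_1\cup\dots\cup U_N$.
\end{enumerate}
If a flow for $t<0$ and a flow for $t>0$ resolve the same conifold, we call the second a \emph{continuation} of the first.
\end{definition}

By (1), a flow and its continuation fit together along $X$ to form a smooth Ricci flow spacetime in the sense of \cite{KL17}. All of its time slices are closed manifolds except the one at $t=0$.

\begin{thm}\label{Main Thm}
Let $(X,g_X)$ be a conifold of order $\nu$, and for each $i$ let $M_i^-$ be a nonflat shrinker asymptotic to $\cone(\Sigma_i)$. Let $0<\mu<\nu$, $k\in\mathbb N$, and $\epsilon>0$. Then there is a metric $G_0$ on $X$ such that $(X,G_0)$ is a conifold of order $\mu$ with the same cones,
\begin{equation}\label{Close Eqn}
\sum_{j=0}^kr^j|\nabla^j(G_0-g_X)|_{g_X}\le\epsilon r^\mu\qquad\text{on }X,
\end{equation}
and the following hold.
\begin{enumerate}
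\item There is a closed Ricci flow $(\cl M^-,G^-(t))$, $-T^-\le t<0$, that resolves $(X,G_0)$ by $M_1^-,\dots,M_N^-$ at rate $\mu$.
\item For every choice of expanders $M_i^+$ asymptotic to $\cone(\Sigma_i)$, this same flow has a continuation $(\cl M^+,G^+(t))$, $0<t\le T^+$, that resolves $(X,G_0)$ by $M_1^+,\dots,M_N^+$ at rate $\mu$.
\end{enumerate}
The manifold $\cl M^\pm$ is obtained from $\ol X$ by replacing a neighborhood of the $i$th vertex with the compact core of $M_i^\pm$.
\end{thm}

Given one shrinker, we may take $\ol X$ to be the suspension of its link, with a metric that is exactly conical near both vertices. Part (1) then recovers \cite[Theorem 1.1]{Sto22}. Multiple singular points in \cite{Sto22} are copies of a single shrinker permuted by a symmetry group, whereas here they are unrelated. The perturbation of $g_X$ cannot be avoided in general, because $G_0$ is necessarily real analytic \cite{Kot13}.

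Part (2) follows from a statement about flows out of conifolds, in which no perturbation is needed. Below, $L$ is the weighted Lichnerowicz Laplacian \eqref{L Eqn}.

\begin{thm}\label{Forward Thm}
Let $(X,g_X)$ be a conifold of order $\nu$, and for each $i$ let $M_i$ be an expander asymptotic to $\cone(\Sigma_i)$.
\begin{enumerate}
\item For every $0<\mu<\nu$, some closed Ricci flow resolves $(X,g_X)$ by $M_1,\dots,M_N$ at rate $\mu$.
\item Suppose that $L$ has an eigenvalue $\lambda\in(0,\nu/2)$ on one of the $M_i$. Then there are $s_0>0$ and Ricci flows $G_s(t)$, $0\le s\le s_0$, on a common closed manifold and time interval, each resolving $(X,g_X)$ by $M_1,\dots,M_N$ at rate $2\lambda$. If $s\ne s'$, then $G_s(t)$ and $G_{s'}(t)$ are non-isometric for all sufficiently small $t$.
\end{enumerate}
\end{thm}

\begin{thm}\label{Nonuniq Thm}
Let $p,q\ge2$ with $n=p+q+1\le9$, and let $N\ge1$. There is a smooth Ricci flow on $S^n$, defined for $-T\le t<0$, that forms $N$ type I conical singularities at $t=0$ and has the following property. For every $j\in\{0,\dots,N\}$, it has uncountably many pairwise non-isometric continuations on the connected sum of $S^n$ with $j$ copies of $S^p\times S^{q+1}$.
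\end{thm}

For example, one smooth metric on $S^5$ can be flowed through a single singular point in uncountably many ways to $S^5$, and in uncountably many ways to $S^2\times S^3$. Products with flat tori give nonuniqueness in all dimensions $n\ge10$ (Remark \ref{Rmk Products}). We obtain no nonuniqueness in dimension four.

Closed Ricci flows out of isolated conical singularities were constructed by Gianniotis and Schulze \cite{GS18}. They require no rate of convergence to the cone, but their cones have nonnegative curvature operator and their proof uses the stability of the expander. In the K\"ahler setting, Chen, Hallgren, and Lavoyer \cite{CHL26a,CHL26b} describe compact flows that pass from a shrinker through a cone to an expander. Deruelle, Ozuch, and Schulze \cite{DOS26} construct the unstable manifold of an unstable expander and distinguish its members up to isometry. Their flows are noncompact and start from the exact cone, and Theorem \ref{Forward Thm}(2) is a closed counterpart of their result. They record the expectation that the expanders of \cite{AK22} are unstable. For Theorem \ref{Nonuniq Thm} we prove that all cones close to the Ricci-flat one in that family have expanders of large index (Proposition \ref{Prop Unstable}).

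For mean curvature flow, closed solutions with prescribed tangent flows were obtained in \cite{LZ24,CLSZ26} by the Wa\.zewski argument of \cite{Sto22}. J.~Chen \cite{Che26} recently proved the analogue of Theorem \ref{Forward Thm}(1) for one singular point and used it to continue those solutions. This is the closest precedent for our method. In particular, the device of adding a compactly supported potential to get a barrier, and then removing it by a spectral decomposition, is used for expanders in \cite{Che26}. Solving the unstable modes from the far end of the time interval is the Lyapunov--Perron method, as in \cite{CM22,DOS26}. An earlier gluing construction for Ricci flow based on inverting the linearized equation is \cite{BrK17}. Here a single linear estimate covers both shrinkers and expanders, and it replaces the Wa\.zewski argument.

Section \ref{Sect Prelim} collects facts about asymptotically conical solitons, and Section \ref{Sect Strategy} explains the plan of the proof. Section \ref{Sect Setup} builds an approximate flow, and Section \ref{Sect Linear} inverts its linearization. Section \ref{Sect Proof} proves Theorems \ref{Main Thm} and \ref{Forward Thm}(1). Section \ref{Sect Nonuniq} proves Theorems \ref{Forward Thm}(2) and \ref{Nonuniq Thm}. Appendix \ref{App Unstable} constructs the unstable expanders, and Appendix \ref{App Constants} gives the order in which constants are chosen.

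\section{Preliminaries on Asymptotically Conical Solitons}\label{Sect Prelim}

\begin{definition}\label{Defn Soliton}
A \emph{soliton of sign} $\sigma\in\{-1,1\}$ is a smooth, complete, connected Riemannian manifold $(M^n,\ol g)$ with a function $f$ such that
\begin{equation}\label{Soliton Eqns}
\nabla^2f=\tfrac12\ol g+\sigma Rc,\qquad R+|\nabla f|^2=f.
\end{equation}
It is \emph{asymptotic to} $\cone(\Sigma)$ if two conditions hold. First, the complement of a compact set can be identified with some $\{r>r_0\}\subset\cone(\Sigma)$ so that the pullback of $\ell^{-2}\ol g$ by $r\mapsto\ell r$ converges to $g_\cone$ in $C^2_{loc}$ as $\ell\to\infty$. Second, with $\ol d$ the distance from a fixed point,
\begin{equation}\label{Curv Decay}
|\nabla^kRm|\le C_k(1+\ol d)^{-2-k}\qquad\text{for all }k\ge0.
\end{equation}
\end{definition}

The second equation in \eqref{Soliton Eqns} only normalizes $f$. For shrinkers, \eqref{Curv Decay} follows from the first condition \cite[Proposition 2.1]{KW15}, so the definition agrees with that of \cite{Sto22}. For expanders, \eqref{Curv Decay} is the customary assumption.

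\subsection{The Self-Similar Flow}

Integrating \eqref{Soliton Eqns} along minimizing geodesics gives $f=\ol d^2/4+O(1+\ol d)$. Thus $f$ is proper and $\nabla f$ is complete. For $\ell>0$, let $D_\ell$ be the flow of $\nabla f$ at time $2\ln\ell$. For $\sigma t>0$, set
$$\phi_t\doteqdot D_{|t|^{-1/2}},\qquad\ol g(t)\doteqdot|t|\phi_t^*\ol g,\qquad F(\cdot,t)\doteqdot|t|\,f\circ\phi_t.$$
Then $\ol g(t)$ is a Ricci flow, and
\begin{equation}\label{Scaling}
D_\ell^*\ol g(\ell^2t)=\ell^2\ol g(t),\qquad F(D_\ell x,\ell^2t)=\ell^2F(x,t).
\end{equation}
The $\ol g(t)$-gradient of $F$ is the fixed vector field $\nabla f$. With respect to $\ol g(t)$, equations \eqref{Soliton Eqns} give
\begin{equation}\label{F Eqns}
\partial_tF=tR,\qquad\nabla^2F=\tfrac12\ol g(t)+tRc,\qquad|\nabla F|^2=F-t^2R.
\end{equation}
The next lemma is known, see \cite[Proposition 2.1]{KW15} and \cite[Section 3.1]{CDS24}. We give a proof that covers both signs.

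\begin{lem}\label{Lem Normal Form}
There are a continuous proper function $r:M\to[0,\infty)$ with $r\circ D_\ell=\ell r$ and an identification of $\{r>0\}$ with $\cone(\Sigma)$, under which $r$ is the radial coordinate and $D_\ell$ is dilation. Moreover, $\ol g(t)$ and $F$ extend smoothly to $\{r>0\}\times\{0\}$ with values $g_\cone$ and $r^2/4$.
\end{lem}

\begin{proof}
Since $tR$ is bounded, $F(\cdot,t)$ converges uniformly as $t\to0$ to a continuous function $F_0$ with $F_0-f$ bounded. Since $f$ is bounded below, $F_0\ge0$. Set $r=2\sqrt{F_0}$. Then $r\circ D_\ell=\ell r$ by \eqref{Scaling}.

By \eqref{Curv Decay}, the flow satisfies $|\nabla^kRm|\le C_kF^{-1-k/2}$ wherever $F>0$. Hence $\ol g(t)$, and then $F$, extend smoothly to $\{r>0\}\times\{0\}$. At $t=0$, \eqref{F Eqns} gives $|\nabla r|=1$ and $\nabla^2r^2=2\ol g(0)$, and $\frac r2\nabla r$ generates the flow $D$. Therefore $(\ell,x)\mapsto D_\ell x$ is an isometry from the cone over $\{r=1\}$ to $(\{r>0\},\ol g(0))$. With a vertex added, this cone and $\cone(\Sigma)$ are both the pointed Gromov--Hausdorff limit of $(M,\ell^{-2}\ol g)$, so they are isometric.
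\end{proof}

We fix such an identification. The sets $\{r\le c\}$, $c>0$, are compact. They are also connected, because $D_\ell$ moves any path in $M$ into such a set when $\ell$ is small. We call $\{r\le1\}$ the \emph{core} of $M$.

\subsection{The Weighted Lichnerowicz Laplacian}

For a symmetric 2-tensor $h$, write $Rm[h]_{ij}=R_{ikjl}h^{kl}$, so that $Rm[g]=Rc$. The Lichnerowicz Laplacian is $\Delta_Lh=\Delta h+2Rm[h]-Rc\circ h-h\circ Rc$. Define
\begin{equation}\label{L Eqn}
L\doteqdot\Delta+\sigma\nabla_{\nabla f}+2Rm\ \text{ on }(M,\ol g),\qquad\ol P\doteqdot\partial_t-\Delta_{L,\ol g(t)}.
\end{equation}
Let $\tau=\sigma\ln|t|$, which increases with $t$ for either sign. Equation \eqref{Soliton Eqns} gives $\cl L_{\nabla f}U=\nabla_{\nabla f}U+U+\sigma(Rc\circ U+U\circ Rc)$, and it follows that
\begin{equation}\label{Conjugation}
\ol P\big(|t|\phi_t^*U(\tau)\big)=\phi_t^*\big((\partial_\tau-L)U\big).
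\end{equation}

\begin{lem}\label{Lem Spectrum}
$L$ is self-adjoint on $L^2_f\doteqdot L^2(e^{\sigma f}dV)$, is bounded above, and has compact resolvent. If $U$ is bounded and compactly supported, then $\|e^{\tau L}U\|_{L^\infty}\le e^{C\tau}\|U\|_{L^\infty}$ for $\tau\ge0$. If $\sigma=1$, then every eigentensor decays with all its derivatives faster than any power of $r$.
\end{lem}

\begin{proof}
We have
$$e^{\sigma f/2}Le^{-\sigma f/2}=\Delta+2Rm-\tfrac14|\nabla f|^2-\tfrac\sigma2\Delta f=\Delta-\tfrac14f+(\text{a bounded endomorphism}).$$
Since $M$ is complete and $f\to\infty$, the first statement follows. The semigroup $e^{\tau L}$ is the strong limit of the Dirichlet semigroups of an exhaustion, and these obey the $L^\infty$ bound by the maximum principle.

If $\sigma=1$ and $K$ is an eigentensor, then $y=e^{f/2}|K|$ lies in $L^2(dV)$ and satisfies $\Delta y\ge-Cy$ weakly. As $M$ has bounded geometry, $y$ is bounded. The coefficients of $L$ grow polynomially, so interior elliptic estimates bound each $|\nabla^kK|$ by a polynomial in $r$ times $e^{-f/2}$.
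\end{proof}

The \emph{index} of an expander is the number of positive eigenvalues of $L$, counted with multiplicity.

\section{Strategy of the Proof of Theorem \ref{Main Thm}}\label{Sect Strategy}

\begin{assumption}\label{Assume}
In Sections \ref{Sect Setup}--\ref{Sect Proof} we fix a sign $\sigma$, a conifold $(X,g_X)$ of order $\nu$, and solitons $M_i$ of sign $\sigma$ asymptotic to $\cone(\Sigma_i)$. We write $(M,\ol g,f)$ for their disjoint union and apply Section \ref{Sect Prelim} to each component. We also fix $\alpha\in(0,1)$ and
$$0<\mu<\nu\qquad\text{with}\qquad\lambda_*\doteqdot\sigma\mu/2\notin\spec L.$$
Constants $C,c>0$ may depend on these data, but never on the time interval.
\end{assumption}

The natural length scale near a vertex is $\rho=\sqrt{r^2+|t|}$. We glue $\ol g(t)$ to $g_X$ to obtain an approximate flow $\hat g(t)$. We then look for a Ricci--DeTurck flow $\hat g+h$ with $|h|\le C\rho^\mu$. This reduces to finding a bounded right inverse of the linearized operator $P$.

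Where $r\gg\sqrt{|t|}$, the function $r^\mu+Btr^{\mu-2}$ is a barrier for $P$ for both signs of $t$. Where $r$ is at most comparable to $\sqrt{|t|}$, the curvature terms can defeat the maximum principle. We therefore first invert $P+V$, where $V$ is a large potential supported in that region. The error is then compactly supported in self-similar coordinates, and we remove it using the spectral decomposition of $L$. The finitely many modes above $\lambda_*$ are controlled by a choice of initial data supported near the core.

All of this is done on compact time intervals that avoid $t=0$, with uniform constants. The two signs differ only in the final limit. For expanders the initial time tends to $0$, so the initial correction disappears and the flow starts exactly at $g_X$. For shrinkers the initial time stays fixed, and the flow ends at $g_X+h(0)$. This is again a conifold, so the construction for expanders applies to it.

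\section{Setup}\label{Sect Setup}

\subsection{The Manifold}

By Lemma \ref{Lem Normal Form}, $(0,4)\times\Sigma$ is an open subset of both $X$ and $M$. Let $\cl M$ be the closed manifold obtained by gluing $X$ to $\{r<4\}\subset M$ along this subset. Then $r$ is defined on $\cl M$ and $X=\{r>0\}$. Set $\rho\doteqdot\sqrt{r^2+|t|}$ and, for a small $T_0\in(0,1]$,
$$\ol{\cl S}\doteqdot\{(x,t)\in M\times\R:\sigma t\ge0,\ \rho>0\},\quad\cl S\doteqdot\{(x,t)\in\cl M\times\R:0\le\sigma t\le T_0,\ \rho>0\}.$$
Note that $\rho\le6$ on $\cl S$. For a smooth tensor $u$, the notation $u=\cl O(\rho^b)$ means that
$$|\nabla^k\partial_t^ju|\le C_{jk}\rho^{b-k-2j}\qquad\text{for all }j,k\ge0.$$

The flow $\ol g(t)$ is smooth on $\ol{\cl S}$. The maps $(x,t)\mapsto(D_\ell x,\ell^2t)$ multiply $\rho$ by $\ell$, and the set $\{\rho=1\}\subset\ol{\cl S}$ is compact. Hence every smooth tensor on $\ol{\cl S}$ that is homogeneous under these maps is $\cl O(\rho^b)$, where $b$ is the degree of homogeneity of its norm. For example, $Rm=\cl O(\rho^{-2})$. For the same reason, $\ol g(t)$ and $g_\cone$ define the same classes $\cl O(\rho^b)$ on $\{2r^2\ge|t|\}$.

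\subsection{The Approximate Flow}

Fix a smooth $\chi:[0,\infty]\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty]$. Let $\eta=\chi(r)$, and define on $\cl S$
\begin{equation}\label{ghat Defn}
\hat g(t)\doteqdot\eta\,\ol g(t)+\chi\big(|t|/r^2\big)\Big[g_X-2tRc(g_X)-\eta\big(g_\cone-2tRc(g_\cone)\big)\Big].
\end{equation}

\begin{lem}\label{Lem Approx}
If $T_0$ is small, then $\hat g$ is a smooth family of metrics on $\cl S$ with $\hat g(0)=g_X$, and $\hat g-\ol g(t)=\cl O(\rho^\nu)$ on $\{r\le3\}$. The error
$$\cl E\doteqdot-\partial_t\hat g-2Rc(\hat g)$$
is $\cl O(\rho^{\nu-2})$ and vanishes on $X\times\{0\}$.
\end{lem}

\begin{proof}
At $t=0$ we have $\ol g(0)=g_\cone$ and $\partial_t\ol g=-2Rc(g_\cone)$. Hence $\hat g=g_X$ and $\partial_t\hat g=-2Rc(g_X)$ there, which gives $\cl E(\cdot,0)=0$.

On $\{r\le1\}$, the difference $\hat g-\ol g(t)$ is the second term of \eqref{ghat Defn}. It is supported in $\{2r^2\ge|t|\}$ and is $\cl O(\rho^\nu)$ by Definition \ref{Defn Conifold}. So $\hat g$ is positive definite on $\{\rho\le\rho_0\}$ for some $\rho_0>0$, and $\cl E=\cl O(\rho^{\nu-2})$ there because $\ol g(t)$ is a Ricci flow. On $\{r\ge\rho_0/2\}$, $\hat g(t)\to g_X$ uniformly, so $\hat g$ is positive definite for small $T_0$. The remaining bounds hold on $\{\rho\ge\rho_0\}$ by compactness.
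\end{proof}

Norms and derivatives on $\cl S$ are taken with respect to $\hat g$. We will solve the Ricci--DeTurck equation
\begin{equation}\label{DeTurck}
\partial_tg=-2Rc(g)+\cl L_Wg,\qquad W^k=g^{ij}\big(\Gamma(g)_{ij}^k-\Gamma(\hat g)_{ij}^k\big).
\end{equation}
By \cite[Lemma 2.1]{Shi89}, for $g=\hat g+u$ this equation reads
\begin{equation}\label{u Eqn}
Pu=\cl E+\cl N(u),\qquad P\doteqdot\partial_t-\Delta_{L,\hat g},
\end{equation}
where
$$\cl N(u)=(g^{ab}-\hat g^{ab})\nabla_a\nabla_bu+g^{-1}*g^{-1}*\nabla u*\nabla u+Rm(\hat g)*\omega(u).$$
Here $\omega$ is a universal smooth function that vanishes to second order at $u=0$.

\subsection{The Norms}\label{Subsect Norms}

By scaling, compactness, and Lemma \ref{Lem Approx}, both $(\ol{\cl S},\ol g(t))$ and $(\cl S,\hat g)$ have bounded geometry at scale $\rho$. That is, there is $\theta>0$ with the following property. At $z=(x,t)$, rescale parabolically by the length $\theta\rho(z)$, translate $t$ to $0$, and take normal coordinates at $z$. On the part of $B_2\times[-4,0]$ that lies over the time interval of the flow, the rescaled metric is then uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives of each order. Moreover, $\rho/\rho(z)\in[\frac12,2]$ there. If $r(x)\ge\sqrt{|t|}$, then also $r/r(x)\in[\frac12,2]$ there.

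In what follows, $J=[t_0,t_1]$ is a compact interval contained in $\{0<\sigma t\le T\}$, where $T\le T_0$. For a symmetric 2-tensor $u$ on $\cl M\times J$ or $M\times J$, and $k\in\{0,2\}$, set
$$\|u\|_{k;b}\doteqdot\sup_z\rho(z)^{-b}\big\|(\theta\rho(z))^{-2}u\big\|_{C^{k,\alpha}}.$$
The parabolic H\"older norm on the right is taken in the coordinates at $z$, on the part of $B_1\times[-1,0]$ that lies over $J$. In particular, $|u|\le C\|u\|_{k;b}\,\rho^b$.

The operators $P$ and $\ol P$ have scalar principal part. We apply the local Schauder estimates in each chart, either in the interior or up to the initial time (see \cite[Theorem IV.10.1]{LSU68} or \cite[Appendix C]{Sto22}). For any function $V=\cl O(\rho^{-2})$ and any locally $C^{2,\alpha}$ tensor $u$, this gives
\begin{equation}\label{Schauder}
\|u\|_{2;b}\le C\Big(\|(P+V)u\|_{0;b-2}+\sup\rho^{-b}|u|+\|u(t_0)\|_{2;b}\Big).
\end{equation}
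The same holds for $\ol P$. The constant depends on $V$ and $b$ but not on $J$.

\begin{lem}\label{Lem Small}
$\|\cl E\|_{0;\mu-2}\to0$ as $T\to0$, uniformly in $J$. If $\|u\|_{2;\mu/2}$ and $\|u'\|_{2;\mu/2}$ are sufficiently small, then
\begin{equation}\label{N Est}
\|\cl N(u)-\cl N(u')\|_{0;\mu-2}\le C\big(\|u\|_{2;\mu/2}+\|u'\|_{2;\mu/2}\big)\|u-u'\|_{2;\mu/2}.
\end{equation}
\end{lem}

\begin{proof}
For any $\delta>0$, the points with $\rho\le\delta$ contribute at most $C\delta^{\nu-\mu}$ to the norm of $\cl E$. The other points contribute at most $C(\delta)T^{1-\alpha/2}$ for small $T$, because $\cl E$ is smooth and vanishes at $t=0$. Estimate \eqref{N Est} follows from the form of $\cl N$, the product rule for H\"older norms, and $\rho\le6$.
\end{proof}

\section{Linear Estimates}\label{Sect Linear}

\subsection{Barriers}

Both background metrics satisfy $|Rm|+|\partial_tg|\le C\rho^{-2}$. By Kato's inequality, there is therefore a constant $\Lambda$ such that the scalar operator $\Box\doteqdot\partial_t-\Delta-\Lambda\rho^{-2}$ satisfies
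\begin{equation}\label{Kato}
(\Box+V)|u|\le|(P+V)u|\qquad\text{wherever }u\ne0,
\end{equation}
for every function $V$. The same holds for $\ol P$.

\begin{lem}\label{Lem Barrier}
There are $B,\Gamma_0\ge1$ such that the following hold for both backgrounds.
\begin{enumerate}
\item For $b\in\{0,\mu\}$, the function $w_b\doteqdot r^b+Btr^{b-2}$ satisfies
$$\tfrac12r^b\le w_b\le\tfrac32r^b\quad\text{and}\quad\Box w_b\ge r^{b-2}\qquad\text{on }\{r\ge\Gamma_0\sqrt{|t|}\}.$$
\item There are a smooth function $V=\cl O(\rho^{-2})$, supported in $\{r\le4\Gamma_0\sqrt{|t|}\}$, and a smooth function $w$ such that, everywhere,
$$c\rho^\mu\le w\le C\rho^\mu\quad\text{and}\quad(\Box+V)w\ge c\rho^{\mu-2}.$$
\end{enumerate}
\end{lem}

\begin{proof}
On $\{r\ge\sqrt{|t|}\}$ we have $|\Delta r^b|\le\Lambda'r^{b-2}$ and $|\Delta r^{b-2}|\le\Lambda'r^{b-4}$ for some $\Lambda'$. Take $B=1+\frac32(\Lambda+\Lambda')$ and $\Gamma_0^2=2B$. On the region in (1) we then have $B|t|\le r^2/2$. This gives the bounds on $w_b$, and
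$$\Box w_b\ge\big(B-\tfrac32\Lambda'-\tfrac32\Lambda\big)r^{b-2}=r^{b-2}.$$

For (2), put $y=r/(\Gamma_0\sqrt{|t|})$ and
$$w=\chi(y)|t|^{\mu/2}+(1-\chi(y))w_\mu,\qquad V=A|t|^{-1}\chi(y/2).$$
Then $w\ge c\rho^\mu$ and $w=\cl O(\rho^\mu)$, with constants independent of $A$. Where $y\ge2$, the claim follows from (1) and $V\ge0$. Where $y\le2$, we have $|\Box w|\le C\rho^{\mu-2}$ and $Vw\ge cA\rho^{\mu-2}$, so it suffices to take $A$ large.
\end{proof}

\subsection{The Equation on the Soliton}

\begin{prop}\label{Prop Model}
There are $\Gamma\ge4\Gamma_0$ and $C$, independent of $J$ and $T$, with the following property. Let $S$ be a tensor on $M\times J$ that is supported in $\{r\le4\Gamma_0\sqrt{|t|}\}$ and has $\|S\|_{0;\mu-2}<\infty$. Then $\ol Pu=S$ has a solution $u$, depending linearly on $S$, such that $u(t_0)=0$ on $\{r\ge\Gamma\sqrt{|t_0|}\}$ and
\begin{equation}\label{Model Ests}
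\|u\|_{2;\mu}\le C\|S\|_{0;\mu-2},\qquad\|u\|_{2;0}\le CT^{\mu/2}\|S\|_{0;\mu-2}.
\end{equation}
\end{prop}

\begin{proof}
Normalize $\|S\|_{0;\mu-2}=1$. Write $S=\phi_t^*\tilde S(\tau)$ for $\tau\in[\tau_0,\tau_1]$, where $\tau_j=\sigma\ln|t_j|$. Then $\tilde S$ is supported in the fixed compact set $\{r\le4\Gamma_0\}$, and $|\tilde S|_{\ol g}\le C|t|^{\mu/2}=Ce^{\lambda_*\tau}$. Hence $\|\tilde S(\tau)\|_{L^2_f}\le Ce^{\lambda_*\tau}$.

\emph{Step 1: the $L^2_f$ estimate.}
Let $E$ be the finite-dimensional sum of the eigenspaces of $L$ with eigenvalues above $\lambda_*$. Let $\Pi$ be the orthogonal projection onto $E$, and let $\gamma=\dist(\lambda_*,\spec L)>0$. With $\zeta=\chi(r/\Gamma_1)$, the map $e\mapsto\Pi(\zeta e)$ tends to the identity of $E$ as $\Gamma_1\to\infty$. Fix $\Gamma_1$ so that it is invertible, and set $\Gamma=\max\{4\Gamma_0,2\Gamma_1\}$. Let $U_0$ be the unique element of $\zeta E$ with
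$$\Pi U_0=-\int_{\tau_0}^{\tau_1}e^{(\tau_0-\tau')L}\Pi\tilde S(\tau')\,d\tau'.$$
The integrand has norm at most $Ce^{\lambda_*\tau_0}e^{-\gamma(\tau'-\tau_0)}$. Since $\zeta E$ is a fixed finite-dimensional space of smooth compactly supported tensors,
\begin{equation}\label{U_0 Est}
\|U_0\|_{L^2_f}+\|U_0\|_{C^3}\le Ce^{\lambda_*\tau_0}.
\end{equation}
Define
$$U(\tau)=e^{(\tau-\tau_0)L}U_0+\int_{\tau_0}^\tau e^{(\tau-\tau')L}\tilde S(\tau')\,d\tau',\qquad u=|t|\phi_t^*U.$$
By parabolic regularity $u$ is locally $C^{2,\alpha}$, and $\ol Pu=S$ by \eqref{Conjugation}. It is linear in $S$ and has the required support at $t_0$. The choice of $U_0$ gives $\Pi U(\tau)=-\int_\tau^{\tau_1}e^{(\tau-\tau')L}\Pi\tilde S(\tau')\,d\tau'$. On $E^\perp$ we have $L\le\lambda_*-\gamma$. Adding the estimates for the two components, we obtain
$$\|U(\tau)\|_{L^2_f}\le Ce^{\lambda_*\tau}\Big(e^{-\gamma(\tau-\tau_0)}+\int_{\tau_0}^{\tau_1}e^{-\gamma|\tau-\tau'|}d\tau'\Big)\le Ce^{\lambda_*\tau}.$$

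\emph{Step 2: the inner region.}
On the fixed compact set $\{r\le2\Gamma\}$, the function $|U|$ is a weak subsolution of a uniformly parabolic equation with bounded coefficients and source $|\tilde S|$. Apply the local $L^2$-to-$L^\infty$ estimate on the time interval $[\tau-1,\tau]\cap[\tau_0,\tau_1]$, using \eqref{U_0 Est} when $\tau\le\tau_0+1$. This yields $|U(\tau)|\le Ce^{\lambda_*\tau}$ on $\{r\le\Gamma\}$. Equivalently,
\begin{equation}\label{Inner Est}
|u|\le C|t|^{\mu/2}\qquad\text{on }\{r\le\Gamma\sqrt{|t|}\}.
\end{equation}

\emph{Step 3: the outer region.}
On $\Omega=\{r\ge\Gamma\sqrt{|t|},\ t\in J\}$ we have $\ol Pu=0$ and $u(t_0)=0$. By Lemma \ref{Lem Spectrum}, $|u|$ is bounded on $M\times J$. Let $w'$ be either $w_\mu$ or $T^{\mu/2}w_0+\delta w_\mu$, where $\delta>0$. Then $|u|/w'\to0$ as $r\to\infty$, so this ratio attains its maximum $m$ on $\Omega$.

Suppose $m>0$. The maximum is then not attained at $t=t_0$. If it were attained at a point with $r>\Gamma\sqrt{|t|}$, we would have $\Box(|u|-mw')\ge0$ there, contrary to \eqref{Kato} and Lemma \ref{Lem Barrier}(1). So it is attained where $r=\Gamma\sqrt{|t|}$, and \eqref{Inner Est} gives $m\le C$. Letting $\delta\to0$, we conclude that
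$$|u|\le C\min\{\rho^\mu,T^{\mu/2}\}\qquad\text{on }M\times J.$$
Finally, apply \eqref{Schauder} with $b=\mu$ and with $b=0$. Since $\rho\le C\sqrt T$ on the supports of $S$ and $u(t_0)$, this gives \eqref{Model Ests}.
\end{proof}

\subsection{The Equation on the Closed Manifold}

Let $\cl Y_J$ be the Banach space of $C^{0,\alpha}$ symmetric 2-tensors on $\cl M\times J$ with norm $\|\cdot\|_{0;\mu-2}$. Let $\cl X_J$ be the Banach space of $C^{2,\alpha}$ symmetric 2-tensors $u$ with $u(t_0)=0$ on $\{r\ge\Gamma\sqrt{|t_0|}\}$, with norm $\|\cdot\|_{2;\mu}$.

\begin{prop}\label{Prop Inverse}
If $T$ is sufficiently small, then $P:\cl X_J\to\cl Y_J$ has a linear right inverse $Q$ whose norm is bounded independently of $J$ and $T$.
\end{prop}

\begin{proof}
Assume $\Gamma\sqrt T\le1$ and let $S\in\cl Y_J$. With $V$ and $w$ as in Lemma \ref{Lem Barrier}, solve the Cauchy problem
$$(P+V)u_1=S\quad\text{on }\cl M\times J,\qquad u_1(t_0)=0.$$
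At a positive maximum $m$ of $|u_1|/w$, inequality \eqref{Kato} gives $|S|\ge m(\Box+V)w\ge cm\rho^{\mu-2}$. Thus $|u_1|\le C\|S\|_{0;\mu-2}\,\rho^\mu$, and \eqref{Schauder} yields
$$\|u_1\|_{2;\mu}+\|Vu_1\|_{0;\mu-2}\le C\|S\|_{0;\mu-2}.$$

The tensor $Vu_1$ is supported in $\{r\le4\Gamma_0\sqrt{|t|}\}$, where $\eta=1$, so we may regard it as a tensor on $M\times J$. For tensors supported in $\{r\le2\}$, the norms defined by $\hat g$ and by $\ol g(t)$ are uniformly equivalent. Let $u_2$ be the solution of $\ol Pu_2=Vu_1$ from Proposition \ref{Prop Model}, and set $Q_0S=u_1+\eta u_2$. Then $Q_0:\cl Y_J\to\cl X_J$ is linear and uniformly bounded, and
$$PQ_0S-S=(P-\ol P)(\eta u_2)+[\ol P,\eta]u_2.$$
By Lemma \ref{Lem Approx}, on $\{r\le3\}$ we have
$$P-\ol P=\cl O(\rho^\nu)*\nabla^2+\cl O(\rho^{\nu-1})*\nabla+\cl O(\rho^{\nu-2}).$$
The commutator is supported in $\{1\le r\le2\}$. Since $\nu>\mu$ and $\rho\le6$, the second estimate in \eqref{Model Ests} gives
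$$\|PQ_0S-S\|_{0;\mu-2}\le C\|u_2\|_{2;0}\le CT^{\mu/2}\|S\|_{0;\mu-2}.$$
When $CT^{\mu/2}\le\frac12$, we take $Q=Q_0(PQ_0)^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{Main Thm}}\label{Sect Proof}

\subsection{The Nonlinear Equation}

For use in Section \ref{Sect Nonuniq}, we allow an additional term $H$. Either $H=0$ and $K=0$, or else $\sigma=1$ and
\begin{equation}\label{H Defn}
H=t^{1+\lambda}\phi_t^*K,\qquad\text{where }K\in L^2_f,\quad LK=\lambda K,\quad2\lambda<\mu\le4\lambda.
\end{equation}
In the second case, Lemma \ref{Lem Spectrum} shows that $H$ extends smoothly by zero to $\{r>0\}\times\{0\}$. By homogeneity $H=\cl O(\rho^{2\lambda})$, and $\ol PH=0$ by \eqref{Conjugation}. So in both cases
\begin{equation}\label{H Ests}
\eta H=\cl O(\rho^{\mu/2}),\qquad P(\eta H)=\cl O(\rho^{\mu-2})\qquad\text{on }\cl S.
\end{equation}

\begin{prop}\label{Prop Nonlinear}
For every sufficiently small $\delta>0$ there are $T,s_0>0$ with the following property. For each $|s|\le s_0$, equation \eqref{DeTurck} has a smooth solution
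$$g_s=\hat g+s\eta H+h\qquad\text{on }\cl S\cap\{|t|\le T\}$$
such that
\begin{equation}\label{h Ests}
|h|\le C\delta\rho^\mu,\qquad|\nabla^kh|\le C_k\rho^{\mu-k}\quad(k\ge1).
\end{equation}
The constants $C,C_k$ do not depend on $\delta$ or $s$. If $\sigma=1$, then $g_s(0)=g_X$.
\end{prop}

\begin{proof}
Let $J\subset\{0<\sigma t\le2T\}$. By \eqref{u Eqn}, a fixed point of
$$\cl F(h)=Q\big(\cl E-sP(\eta H)+\cl N(s\eta H+h)\big)$$
gives a solution on $\cl M\times J$. On the closed ball of radius $\delta$ in $\cl X_J$, estimates \eqref{N Est} and \eqref{H Ests} give
\begin{align*}
\|\cl F(h)\|_{2;\mu}&\le C\big(\|\cl E\|_{0;\mu-2}+|s|+(|s|+\delta)^2\big),\\
\|\cl F(h)-\cl F(h')\|_{2;\mu}&\le C(|s|+\delta)\|h-h'\|_{2;\mu}.
\end{align*}
Choose $\delta$ small, and then $s_0$ and $T$ small using Lemma \ref{Lem Small}. Then $\cl F$ is a contraction of this ball for every $J$. Let $h_J$ be its fixed point.

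If $\sigma=-1$, take $J=[-2T,t_1]$ with $t_1\nearrow0$. If $\sigma=1$, take $J=[t_0,2T]$ with $t_0\searrow0$. By Arzel\`a--Ascoli, a subsequence of the $h_J$ converges locally to a solution $h$ with $\|h\|_{2;\mu}\le\delta$. Over compact subsets of $X$ this is a uniform $C^{2,\alpha}$ bound, so $h$ extends to $X\times\{0\}$. If $\sigma=-1$, then $h(-2T)=0$ on $\{r\ge\Gamma\sqrt{2T}\}$. If $\sigma=1$ and $x\in X$, then $h_J(x,t_0)=0$ for small $t_0$ and $\partial_th_J(x,\cdot)$ is uniformly bounded. Hence $h(x,0)=0$, and so $g_s(0)=g_X$.

It remains to bound higher derivatives at a point $z=(x,t)$ with $|t|\le T$. Use the backward parabolic cylinder at $z$ of size $\theta'\rho(z)$, cut off at the initial time of the flow. Here $\theta'\le\theta$ depends only on $\theta$ and $\Gamma$. We claim that $h$ vanishes on the bottom of the cylinder whenever the cylinder reaches the initial time. For $\sigma=1$ we have just shown this. For $\sigma=-1$, reaching time $-2T$ forces $\theta'^2(r(x)^2+T)\ge T$. For small $\theta'$ this gives $r(x)\ge2\Gamma\sqrt{2T}$, so $r\ge\Gamma\sqrt{2T}$ on the cylinder, and the claim follows.

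In the rescaled coordinates, $\rho(z)^{-\mu}h$ is bounded in $C^{2,\alpha}$. It solves a uniformly parabolic linear system with scalar principal part, whose coefficients are uniformly smooth functions of the coordinates, $h$, and $\partial h$. The source is the rescaling of $\cl E-sP(\eta H)+\cl N(s\eta H)=\cl O(\rho^{\mu-2})$, so it is bounded in every $C^k$. Differentiating in space and iterating the Schauder estimates proves \eqref{h Ests}. Smoothness in time follows from the equation.
\end{proof}

Pulling back by $\phi_t^{-1}$ and using Lemma \ref{Lem Approx} and \eqref{h Ests}, we find that
\begin{equation}\label{Expansion}
|t|^{-1}(\phi_t^{-1})^*g_s(t)=\ol g+s|t|^\lambda K+O(|t|^{\mu/2})
\end{equation}
in every $C^k$ norm on compact subsets of $M$. We also have
\begin{equation}\label{Rm W Ests}
|Rm(g_s)|\le C\rho^{-2},\qquad|\nabla^kW|\le C_k\rho^{\mu/2-1-k}.
\end{equation}

\subsection{Returning to Ricci Flow}

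Because $\rho=r$ at $t=0$, estimate \eqref{h Ests} shows that $(X,g_s(0))$ is a conifold of order $\mu$.

\begin{prop}\label{Prop Resolves}
After decreasing $T$ independently of $s$, there are diffeomorphisms $\psi_t$ of $\cl M$ such that $G_s(t)=\psi_t^*g_s(t)$ is a Ricci flow that resolves $(X,g_s(0))$ by $M_1,\dots,M_N$. The rate is $\mu$ if $H=0$, and $2\lambda$ in the case \eqref{H Defn}.
\end{prop}

\begin{proof}
Let $\partial_t\psi_t=-W\circ\psi_t$ for $0<\sigma t\le T$, with $\psi_{\sigma T}=Id$. Since $\cl M$ is closed, $\psi_t$ exists, and $G_s$ is a Ricci flow. We check the four conditions of Definition \ref{Defn Resolves}.

(1) The vector field $W$ is smooth on $\cl S\cap\{|t|\le T\}$. So for each $x\in X$ there is a unique integral curve $\gamma_x$ of $-W$ with $\gamma_x(0)=x$. It exists for $0\le\sigma t\le T$, because $\cl M$ is closed. The map $\iota(x)=\gamma_x(\sigma T)$ is an injective local diffeomorphism, and $\psi_t(\iota(x))=\gamma_x(t)$. Hence $\iota^*G_s(t)$ is smooth up to $t=0$, where it equals $g_s(0)$.

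For Gromov--Hausdorff convergence we may use $g_s(t)$ in place of $G_s(t)$. Let $\sqrt{|t|}\le\beta\le1$. The connected set $M_i\cap\{r\le\sqrt{|t|}\}$ has diameter at most $C\sqrt{|t|}$, and $|\partial_r|\le C$ on $\{\sqrt{|t|}\le r\le1\}$. So $M_i\cap\{r\le\beta\}$ has diameter at most $C\beta$. On $\{r\ge\beta\}$, $g_s(t)\to g_s(0)$ uniformly. The upper limit of the Gromov--Hausdorff distance is therefore at most $CN\beta$, and $\beta$ is arbitrary.

(2) Let $U_i=M_i\cap\{r<2\}$. Since $|W|$ and $|\nabla r|$ are bounded on $\{1\le r\le3\}$, for small $T$ we have
\begin{equation}\label{Drift}
M_i\cap\{r\le1\}\subset\psi_t(U_i)\subset M_i\cap\{r<3\}.
\end{equation}
Set $\Phi_{i,t}=\phi_t\circ\psi_t|_{U_i}$. Its image contains $M_i\cap\{r\le|t|^{-1/2}\}$, and \eqref{Expansion} gives the rate.

(3) By \eqref{Scaling} and \eqref{Expansion}, $g^\ell(t)\doteqdot\ell^{-2}D_\ell^*g_s(\ell^2t)\to\ol g(t)$ locally smoothly. The rescaled Ricci flow in (3) is the pullback of $g^\ell(t)$ by
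$$D_\ell^{-1}\circ\psi_{\ell^2t}\circ\psi_{\sigma\ell^2}^{-1}\circ D_\ell.$$
These maps equal the identity at $t=\sigma$ and are generated by the rescalings of $-W$. By \eqref{Rm W Ests} those vector fields tend to zero locally with all derivatives, so the maps converge to the identity.

(4) This follows from \eqref{Rm W Ests} and \eqref{Drift}.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem \ref{Forward Thm}(1)]
The spectrum of $L$ is discrete, so Assumption \ref{Assume} holds with $\sigma=1$ after slightly increasing $\mu$. Apply Propositions \ref{Prop Nonlinear} and \ref{Prop Resolves} with $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main Thm}]
Take $\sigma=-1$ and $M_i=M_i^-$. Choose $\mu'\in(\mu,\nu)$ with $-\mu'/2\notin\spec L$. Apply Propositions \ref{Prop Nonlinear} and \ref{Prop Resolves} with $\mu'$ in place of $\mu$ and $H=0$. Then $G_0\doteqdot g_X+h(0)$ makes $X$ a conifold of order $\mu'$, and (1) holds.

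Interpolating between the $C^0$ and $C^{2k}$ bounds of \eqref{h Ests} on balls of radius $\theta r$ gives
$$r^j|\nabla^jh(0)|\le C\delta^{1/2}r^{\mu'}\qquad(0\le j\le k),$$
with $C$ independent of $\delta$. So \eqref{Close Eqn} holds for small $\delta$. No expander has entered the construction so far. Part (2) is now Theorem \ref{Forward Thm}(1) applied to $(X,G_0)$, whose order $\mu'$ exceeds $\mu$.
\end{proof}

\section{Nonuniqueness}\label{Sect Nonuniq}

To tell the flows $G_s$ apart, we show that the term $st^\lambda K$ in \eqref{Expansion} cannot be changed by diffeomorphisms, except through isometries of the expander. For the exact cone, compare \cite[Theorem A(4)]{DOS26}.

\subsection{Unstable Modes Are Not Lie Derivatives}

On a nonflat asymptotically conical expander, every function with vanishing Hessian is constant. Otherwise the manifold would split off a line, and the curvature decay would force it to be flat. By \eqref{Soliton Eqns}, isometries between such expanders therefore preserve $f$. In particular, Killing fields commute with $\nabla f$.

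\begin{lem}\label{Lem No Gauge}
Let $(M,\ol g,f)$ be a nonflat asymptotically conical expander. Suppose that $K\in L^2_f$ satisfies $LK=\lambda K$ with $\lambda>0$, and that $K=\cl L_Y\ol g$ for a smooth vector field $Y$. Then $K=0$.
\end{lem}

\begin{proof}
Along any Ricci flow, diffeomorphism invariance of the Ricci tensor gives
$$(\partial_t-\Delta_L)\cl L_{Y_t}g=\cl L_{\partial_tY_t-\Delta Y_t-Rc(Y_t)}\,g.$$
Apply this to $\ol g(t)$ and $Y_t=\phi_t^*Y$ at $t=1$, and use \eqref{Conjugation}. With $\Delta_f=\Delta+\nabla_{\nabla f}$, we get
$$L(\cl L_Y\ol g)=\cl L_{\cl DY}\ol g,\qquad\cl DY\doteqdot\Delta Y+Rc(Y)+[\nabla f,Y]=\Delta_fY-\tfrac12Y.$$
So $Z=\cl DY-\lambda Y$ is a Killing field. It satisfies $\Delta Z+Rc(Z)=0$ and $[\nabla f,Z]=0$, hence $\cl DZ=0$. Replacing $Y$ by $Y+Z/\lambda$ leaves $K$ unchanged and gives
\begin{equation}\label{Y Eqn}
\Delta_fY=(\lambda+\tfrac12)Y.
\end{equation}

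Next we show that $Y$ grows at most linearly. Up to a linear expression in $\nabla K$, the second derivative $\nabla_a\nabla_bY_c$ equals $\pm R_{bcad}Y^d$. Differentiating \eqref{Soliton Eqns} shows that $|R_{bcad}\nabla^af|\le C|\nabla Rc|\le Cr^{-3}$. On $\{r\ge1\}$, the field $\partial_r=2\nabla f/r$ is bounded, and $\nabla K$ decays rapidly by Lemma \ref{Lem Spectrum}. Therefore
$$|\nabla_{\partial_r}Y|\le C|\nabla Y|,\qquad|\nabla_{\partial_r}\nabla Y|\le Cr^{-4}|Y|+Cr^{-2}.$$
Along a ray, let $m(r)=1+\sup_{[1,r]}|\nabla Y|$. Then $|Y|\le Crm(r)$, and so $m'\le Cr^{-2}m$. Thus $m$ is bounded uniformly over all rays, and $|Y|\le Cr$ on $\{r\ge1\}$.

Finally, \eqref{Soliton Eqns} gives $\Delta_ff=f+n/2$. Evaluating at a minimum of $f$ shows that $y\doteqdot f+n/2+1\ge1$. Choose $\frac12<\beta<\min\{1,\lambda+\frac12\}$. Then $\Delta_fy^\beta\le\beta y^\beta$, and $|Y|/y^\beta\to0$ at infinity. At a positive maximum of this ratio, \eqref{Y Eqn} would give $(\lambda+\frac12)|Y|\le\Delta_f|Y|\le\beta|Y|$, which is impossible. Hence $Y=0$.
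\end{proof}

\begin{lem}\label{Lem Linearize}
Let $(M,\ol g)$ be complete and connected, and let $\epsilon_j\searrow0$. Suppose that metrics $g_j,g_j'$ and maps $\Theta_j$, defined on domains exhausting $M$, satisfy $\Theta_j^*g_j'=g_j$ and, in $C^\infty_{loc}$,
$$g_j=\ol g+\epsilon_jK+o(\epsilon_j),\qquad g_j'=\ol g+\epsilon_jK'+o(\epsilon_j),\qquad\Theta_j\to Id.$$
Then $K-K'=\cl L_Y\ol g$ for some smooth vector field $Y$.
\end{lem}

\begin{proof}
The isometry group of $\ol g$ acts freely on the bundle of linear frames. Fix a Riemannian metric on this bundle and a frame $e$ at a point $x$. Let $\cl T$ be a submanifold through $e$ whose tangent space at $e$ is complementary to that of the orbit. By the inverse function theorem, there are isometries $I_j\to Id$ with $d(I_j\circ\Theta_j)e\in\cl T$. Replace $\Theta_j$ by $I_j\circ\Theta_j$ and $g_j'$ by $(I_j)_*g_j'$. This preserves the hypotheses. Set $\delta_j=\epsilon_j+\dist(d\Theta_je,e)$.

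Near $x$ we have $\Theta_j=\exp^{g_j'}_{\Theta_j(x)}\circ\,d\Theta_j\circ(\exp_x^{g_j})^{-1}$. So $\Theta_j=Id+O(\delta_j)$ there in every $C^k$ norm. Repeating this along chains of small balls gives the same estimate on every compact set. Write $\Theta_j=\exp^{\ol g}(\delta_jY_j)$. Along a subsequence, $Y_j\to Y$ in $C^\infty_{loc}$ and $\epsilon_j/\delta_j\to\beta\in[0,1]$. Dividing $\Theta_j^*g_j'-g_j=0$ by $\delta_j$ and passing to the limit gives
$$\cl L_Y\ol g=\beta(K-K').$$
If $\beta=0$, then $Y$ is a Killing field of a complete manifold, so its lift to the frame bundle is tangent to the orbit at $e$. But in that case the lift at $e$ is also a unit vector tangent to $\cl T$, a contradiction. So $\beta>0$, and $Y/\beta$ is the desired field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Forward Thm}(2)]
Suppose $\lambda$ is an eigenvalue on $M_1$. Let $K\ne0$ be an eigentensor, extended by zero to the other components. Note that $M_1$ is not flat, since otherwise $L\le0$. Choose $\mu\in(2\lambda,\min\{4\lambda,\nu\})$ with $\mu/2\notin\spec L$. Propositions \ref{Prop Nonlinear} and \ref{Prop Resolves}, with $H$ as in \eqref{H Defn}, give flows $G_s$ that resolve $(X,g_X)$ at rate $2\lambda$.

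Let $0\le s'<s\le s_0$. Suppose there are $t_j\searrow0$ and isometries from $(\cl M,g_s(t_j))$ to $(\cl M,g_{s'}(t_j))$. Conjugating by $\phi_{t_j}$ gives maps $\Theta_j$ that are isometries between the rescaled metrics in \eqref{Expansion}. Pick $x\in M_1$ with $Rm(x)\ne0$. At $\phi_{t_j}^{-1}(x)$, the curvature of $g_s(t_j)$ is at least $c/t_j$. By \eqref{Rm W Ests}, the image of this point lies in $\{r\le C\sqrt{t_j}\}$. Thus $\Theta_j(x)$ stays in a compact subset of $M$. A subsequence of the $\Theta_j$ therefore converges locally smoothly to an isometry $I$ from $M_1$ onto a component of $M$.

Apply Lemma \ref{Lem Linearize} to $I^{-1}\circ\Theta_j$ with $\epsilon_j=t_j^\lambda$, noting that $t_j^{\mu/2}=o(\epsilon_j)$. It shows that $sK-s'I^*K$ is a Lie derivative of $\ol g$ on $M_1$. Since $I$ preserves $f$, this tensor lies in the $\lambda$-eigenspace of $L$, and $\|I^*K\|_{L^2_f}\le\|K\|_{L^2_f}$. Lemma \ref{Lem No Gauge} gives $sK=s'I^*K$. Hence $s\le s'$, a contradiction.
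\end{proof}

\subsection{Proof of Theorem \ref{Nonuniq Thm}}

Let $p_1,p_2\ge2$ with $d\doteqdot p_1+p_2\le8$. For $\ol x_1,\ol x_2>0$, let $\cone[\ol x_1,\ol x_2]$ denote the cone
$$dr^2+\frac{(p_1-1)r^2}{\ol x_1}g_{S^{p_1}}+\frac{(p_2-1)r^2}{\ol x_2}g_{S^{p_2}}.$$
It is Ricci-flat when $\ol x_1=\ol x_2=d-1$. We use the following two results. The second is proved in Appendix \ref{App Unstable}.

\begin{thm}[{\cite[Theorem B]{AK22}}]\label{Thm AK}
There is a sequence of smooth, complete, asymptotically conical, doubly warped gradient shrinkers on $\R^{p_1+1}\times S^{p_2}$ whose cones $\cone[\ol x_1,\ol x_2]$ satisfy $(\ol x_1,\ol x_2)\to(d-1,d-1)$.
\end{thm}

\begin{prop}\label{Prop Unstable}
For every $m\ge1$ there is a neighborhood of $(d-1,d-1)$ such that, for each $(\ol x_1,\ol x_2)$ in it, some doubly warped expander on $\R^{p_1+1}\times S^{p_2}$ is asymptotic to $\cone[\ol x_1,\ol x_2]$ and has index at least $m$.
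\end{prop}

\begin{proof}[Proof of Theorem \ref{Nonuniq Thm}]
Apply Proposition \ref{Prop Unstable} with $m=1$ to both $(p_1,p_2)=(p,q)$ and $(p_1,p_2)=(q,p)$, and then apply Theorem \ref{Thm AK}. We obtain one cone over $S^p\times S^q$ and three solitons asymptotic to it: a shrinker $M^-$ on $\R^{p+1}\times S^q$, an expander $M'$ on $\R^{p+1}\times S^q$, and an expander $M''$ on $S^p\times\R^{q+1}$. The two expanders have positive eigenvalues $\lambda'$ and $\lambda''$.

Choose $N$ disjoint balls in $S^n$ and a standardly embedded, standardly framed $S^q$ in each. Let $X$ be the complement of these spheres. Each end of $X$ is a punctured tubular neighborhood $(0,4)\times S^p\times S^q$. Give $X$ a metric that equals the cone metric on $\{r\le1\}$. This is a conifold of every order. Apply Theorem \ref{Main Thm} with $M_i^-=M^-$ and $\mu>2\max\{\lambda',\lambda''\}$.

For doubly warped solitons, the identification in Lemma \ref{Lem Normal Form} may be taken to change only the radial coordinate. So gluing in $M^-$ or $M'$ restores the deleted sphere, and $\cl M^-=S^n$. Gluing in $M''$ performs surgery on that sphere, which amounts to a connected sum with $S^p\times S^{q+1}$. Now apply Theorem \ref{Forward Thm}(2) to the conifold $(X,G_0)$ of order $\mu$, using $M''$ at $j$ vertices and $M'$ at the others.
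\end{proof}

\begin{remark}\label{Rmk Products}
For $n\ge10$, take the product of the five-dimensional flows with a fixed flat torus of dimension $n-5$. The result is a closed flow that becomes singular along tori and extends to uncountably many Ricci flow spacetimes with closed slices for $t\ne0$. These are still pairwise non-isometric. Indeed, the five-dimensional factors are compact and simply connected, so they can be recovered from the de Rham decomposition of the universal cover.
\end{remark}

\appendix

\section{Unstable Doubly Warped Expanders}\label{App Unstable}

We prove Proposition \ref{Prop Unstable} by a shooting argument. The existence of many expanders asymptotic to these cones is \cite[Theorem A]{AK22}, and we use the same mechanism, namely the oscillation of B\"ohm's Ricci-flat metric about its cone. The instability of that cone is shown in \cite{HHS14}. We give a full argument because we need to know the index of the expanders that it produces.

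\subsection{The Family}

Let $n=d+1$. On $\R^{p_1+1}\times S^{p_2}$ consider
$$g=ds^2+a_1(s)^2g_{S^{p_1}}+a_2(s)^2g_{S^{p_2}},\qquad f=f(s),$$
with $a_1(0)=0$, $a_1'(0)=1$, $a_2(0)=b>0$, and $a_2'(0)=f'(0)=0$. Set
$$u_i=\frac{a_i'}{a_i},\qquad A_i=\frac{p_i-1}{a_i^2},\qquad\xi=f'+p_1u_1+p_2u_2.$$
We use two known facts.
\begin{enumerate}
\item[(F1)] For given $\epsilon\ge0$, $b>0$, and $f''(0)$, the equation $\nabla^2f=Rc+\frac\epsilon2g$ has a smooth solution of this form near $s=0$. It is unique up to adding a constant to $f$, and it depends continuously on the data in $C^\infty_{loc}$. This is the standard singular initial value problem; see \cite{Buz11,AK22}.
\item[(F2)] For $\epsilon=0$, $b=1$, and $f''(0)=0$, the function $f$ is constant and $g$ is B\"ohm's complete Ricci-flat metric. It is asymptotic to the Ricci-flat cone: $s^2A_i\to d-1$ and $su_i\to1$ as $s\to\infty$ \cite{Boh98,Boh99}.
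\end{enumerate}

Now take $\epsilon=1$, normalize $f$ by \eqref{Soliton Eqns}, and put $v=f+n/2$. The soliton equations give
\begin{equation}\label{ODE}
u_i'+\xi u_i=\tfrac12+A_i,\qquad\xi'=\tfrac12-p_1u_1^2-p_2u_2^2,\qquad v''+\xi v'=v.
\end{equation}
We parametrize solutions by $b>0$ and $c\doteqdot v(0)=(p_1+1)f''(0)$, and we only consider $c\ge1$.

\begin{lem}\label{Lem Family}
Each solution is a complete expander asymptotic to a cone $\cone[\ol x_1,\ol x_2]$. Locally uniformly in $(b,c)$, as $s\to\infty$,
$$\xi=s/2+O(1),\qquad s^2A_i=\ol x_i+O(1/s).$$
In particular, $\ol x_1$ and $\ol x_2$ are continuous in $(b,c)$.
\end{lem}

\begin{proof}
Multiplying the first and third equations of \eqref{ODE} by $e^fa_1^{p_1}a_2^{p_2}$ and integrating from $0$ shows that $u_i>0$ and $v'>0$ for $s>0$. Thus $u_i,v'<\xi$, while $\xi'\le\frac12$ and $A_i$ decreases. So the solution exists for all $s$.

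From now on $s\ge1$, and constants are locally uniform in $(b,c)$. Since $u_i'\le C-u_i^2$, the $u_i$ are bounded. The function $z=v'/\sqrt v$ satisfies
$$z'=\sqrt v\Big(1-z^2-\frac{(p_1u_1+p_2u_2)z}{\sqrt v}-\frac{z^2}{2v}\Big).$$
As $v\ge1$, this is positive when $z$ is small. Hence $z\ge1/C$. It follows that $\sqrt v\ge s/C$, and so $\xi\ge v'\ge s/C$. By comparison, for any function $y$ and any $k\ge0$,
\begin{equation}\label{Comparison}
y'+\xi y\le Cs^{-k}\quad\Longrightarrow\quad y\le C's^{-k-1},
\end{equation}
where $C'$ also depends on $y(1)$.

Applied to $u_i$, this gives $u_i=O(1/s)$, and then $\xi=s/2+O(1)$. Next, $y=u_i-1/s$ satisfies $y'+\xi y=A_i+O(1/s)$. Applying \eqref{Comparison} to $-y$ gives $u_i\ge1/s-C/s^2$, hence $A_i=O(s^{-2})$. Applying it to $y$ then gives $u_i=1/s+O(s^{-2})$. Therefore $\ln(a_i/s)$ converges with error $O(1/s)$.

Finally, suppose $u_i^{(j)}=O(s^{-1-j})$ for $j<k$ and $i=1,2$. Differentiating the first equation of \eqref{ODE} $k$ times gives $(u_i^{(k)})'+\xi u_i^{(k)}=O(s^{-k})$, so $u_i^{(k)}=O(s^{-1-k})$. Hence the blow-downs of $g$ converge smoothly to the cone, which verifies Definition \ref{Defn Soliton}.
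\end{proof}

We record the cone by the two continuous functions
$$\cl R\doteqdot p_1\ol x_1+p_2\ol x_2-d(d-1),\qquad w_\infty\doteqdot\tfrac12\ln(\ol x_2/\ol x_1).$$
They determine $(\ol x_1,\ol x_2)$, and both vanish at the Ricci-flat cone.

\begin{lem}\label{Lem Sides}
There is $c_*>1$ such that $\cl R(b,1)<-1$ and $\cl R(b,c_*)>1$ for all $b>0$.
\end{lem}

\begin{proof}
By \eqref{ODE}, the function $y=a_i^2+2(p_i-1)$ satisfies $y''+\xi y'=y+4(a_i')^2\ge y$. So $e^fa_1^{p_1}a_2^{p_2}(y'v-yv')$ is nondecreasing, and it vanishes at $s=0$. Hence $y/v\ge2(p_i-1)/c$. Since $v/s^2\to\frac14$, we obtain $\ol x_i\le2c$. For $c=1$ this gives $\cl R\le d(3-d)\le-4$.

Now suppose that $\cl R(b,c)\le1$. We show that $c$ is bounded in terms of $n$. We have $\ol x_i\le d^2$, so the radii of both spheres in the link are at least $1/d$. Fix a point $x$ of the cone with $r(x)=1$. There are then $r_0,\kappa>0$, depending only on $n$, such that $B(x,r_0)$ has $|Rm|<r_0^{-2}$ and volume greater than $\kappa r_0^n$. By Lemma \ref{Lem Normal Form}, the same holds for the self-similar flow $\ol g(t')$ when $t'>0$ is small.

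This flow is complete and has bounded curvature for $t\ge t'$. Under these hypotheses, pseudolocality \cite{Per02,CTY11,Lu10} gives $t_*=t_*(n,r_0,\kappa)>0$ such that $|Rm|(x,t)\le1/t_*$ for $t'\le t\le t'+t_*$. Let $t'\to0$ and integrate $\partial_tF=tR$ from $F(x,0)=\frac14$. This gives
$$t_*(c-n/2)=t_*\min f\le F(x,t_*)\le\tfrac14+C(n)t_*.$$
Thus $c$ is bounded in terms of $n$, and any larger $c_*$ will do.
\end{proof}

\subsection{Oscillation and Index}

Let $w=\frac12\ln(A_2/A_1)$. Then $w\to-\infty$ as $s\to0$ and $w\to w_\infty$ as $s\to\infty$, both locally uniformly in $(b,c)$. Since $w'=u_1-u_2$, equations \eqref{ODE} give
\begin{equation}\label{w Eqn}
w''+\xi w'+\cl Qw=0,
\end{equation}
where $\cl Q=(A_2-A_1)/w$ is continuous and lies between $2A_1$ and $2A_2$. In particular, the zeros of $w$ are simple. Let $Z(b,c)$ be their number.

\begin{lem}\label{Lem Zeros}
$Z$ is finite. It is locally constant where $w_\infty\ne0$. Near a parameter with $w_\infty=0$ and $Z=k$, every parameter has either $Z=k$, or $Z=k+1$ and $w_\infty\ne0$.
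\end{lem}

\begin{proof}
By Lemma \ref{Lem Family}, the function $y=1+1/s$ satisfies $y''+\xi y'+\cl Qy=-\frac1{2s}+O(s^{-2})<0$ for $s\ge s_1$, where $s_1$ is locally uniform. So $w/y$ has no positive local maximum and no negative local minimum in $(s_1,\infty)$. Hence $w$ has at most one zero in $[s_1,\infty]$, where $\infty$ counts as a zero if $w_\infty=0$. In particular, $Z$ is finite.

At a given parameter, enlarge $s_1$ so that all zeros lie in $(0,s_1)$. Since they are simple, nearby parameters have the same number of zeros in $(0,s_1]$. They have at most one further zero, and if they have one then their $w_\infty$ is nonzero. If $w_\infty\ne0$ at the given parameter, uniform convergence at infinity excludes a further zero.
\end{proof}

\begin{lem}\label{Lem Small b}
As $b\to0$, both $Z(b,c)$ and the index tend to infinity, uniformly for $c\in[1,c_*]$.
\end{lem}

\begin{proof}
The pair $(b^{-2}g,f-f(0))$ is the solution in (F1) with data $\epsilon=b^2$, $a_2(0)=1$, and $f''(0)=b^2c/(p_1+1)$. As $b\to0$, it converges locally smoothly to B\"ohm's metric with zero potential, uniformly in $c$.

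On B\"ohm's metric, \eqref{w Eqn} holds with $s\xi\to d$ and $s^2\cl Q\to2(d-1)$. Since $d\le8$,
\begin{equation}\label{Hardy}
\frac{(d-1)^2}4<2(d-1).
\end{equation}
For large $s$ and away from the zeros of $w$, the function $z=sw'/w$ therefore satisfies
$$sz'=-z^2-(s\xi-1)z-s^2\cl Q\le-(1+z^2)/C.$$
So $z$ cannot stay finite on a half-line, and $w$ has infinitely many simple zeros. Any finite number of them persist for small $b$.

For the index, consider $k_0=p_1^{-1}a_1^2g_{S^{p_1}}-p_2^{-1}a_2^2g_{S^{p_2}}$, which is parallel along $\partial_s$. The sectional curvature is $a_i^{-2}-u_i^2$ on planes tangent to $S^{p_i}$, and $-u_1u_2$ on planes spanned by one direction from each sphere. Also $|\nabla k_0|^2=2\sum_iu_i^2/p_i$. Hence
$$2\langle Rm[k_0],k_0\rangle-|\nabla k_0|^2=\frac{2A_1}{p_1}+\frac{2A_2}{p_2}-2(u_1-u_2)^2\doteqdot\cl V\,|k_0|^2,$$
where $|k_0|^2=p_1^{-1}+p_2^{-1}$. For $y\in C_c^\infty(0,\infty)$, it follows that $(L(yk_0),yk_0)_{L^2_f}$ is a positive multiple of
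\begin{equation}\label{Form}
\int_0^\infty\big(\cl Vy^2-(y')^2\big)e^fa_1^{p_1}a_2^{p_2}\,ds.
\end{equation}
The sign of \eqref{Form} is unchanged by scaling the metric or adding a constant to $f$.

On B\"ohm's metric, $s^2\cl V\to2(d-1)$. The sharp constant in Hardy's inequality for the measure $s^dds$ is $(d-1)^2/4$. So by \eqref{Hardy}, some $y_0\in C_c^\infty(0,\infty)$ has
$$\int_0^\infty\big(2(d-1)s^{-2}y_0^2-(y_0')^2\big)s^d\,ds>0.$$
Thus \eqref{Form} is positive on B\"ohm's metric for $y=y_0(\cdot/\ell)$ whenever $\ell$ is large. Given $m$, choose $m$ such functions with disjoint supports. They still make \eqref{Form} positive for $b^{-2}g$ when $b$ is small. By the min-max principle, the index is then at least $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop Unstable}]
Choose $b_2$ so that the index is at least $m$ on $(0,b_2]\times[1,c_*]$. Since $Z$ is locally bounded, we can choose $k$ with $Z<k$ on $\{b_2\}\times[1,c_*]$. Then choose $b_1<b_2$ with $Z>k$ on $\{b_1\}\times[1,c_*]$. Divide the rectangle $\cl B=[b_1,b_2]\times[1,c_*]$ into
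$$\cl B_0=\{Z=k,\ w_\infty=0\},\qquad\cl B_+=\{Z>k\},\qquad\cl B_-=\{Z\le k\}\setminus\cl B_0.$$
By Lemma \ref{Lem Zeros}, $\cl B_0$ is closed and $\cl B_\pm$ are open. Since $\cl B$ is connected, $\cl B_0$ is nonempty. The same lemma gives a compact neighborhood $\cl U$ of $\cl B_0$ in $\cl B$ on which $Z\in\{k,k+1\}$ and $w_\infty$ vanishes only on $\cl B_0$. Define
$$\Upsilon=\pm\big(|w_\infty|+\dist(\cdot,\cl U)\big)\ \text{ on }\cl B_\pm,\qquad\Upsilon=0\ \text{ on }\cl B_0.$$
This function is continuous and vanishes exactly on $\cl B_0$. For large $s$ the sign of $w$ is $(-1)^{Z+1}$, so $\Upsilon=(-1)^kw_\infty$ on $\cl U$. By compactness there is $\delta>0$ such that $\Upsilon>\delta$ on $\{b=b_1\}$, $\Upsilon<-\delta$ on $\{b=b_2\}$, and $|\Upsilon|>\delta$ outside $\cl U$.

Let $|\cl R_*|\le1$ and $|w_*|\le\delta$. By Lemma \ref{Lem Sides} and the Poincar\'e--Miranda theorem, some point of $\cl B$ has $\cl R=\cl R_*$ and $\Upsilon=(-1)^kw_*$. This point lies in $\cl U$, so it has $w_\infty=w_*$. The cones with these values of $(\cl R,w_\infty)$ fill a neighborhood of the Ricci-flat cone, and every expander in $\cl B$ has index at least $m$.
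\end{proof}

\section{Constants}\label{App Constants}

The parameters of Sections \ref{Sect Setup}--\ref{Sect Proof} are chosen in the following order. None of them depends on the interval $J$.
\begin{itemize}
\item The conifold, the solitons, $\alpha$, and $\mu$ are fixed in Assumption \ref{Assume}.
\item $T_0$ and $\theta$ make $\hat g$ a metric with bounded geometry at scale $\rho$.
\item $\Lambda$, $B$, $\Gamma_0$, and $A$ define the barriers and the potential $V$.
\item $\Gamma_1$ and $\Gamma$ bound the support of the initial correction.
\item $\delta$ is the radius of the ball in the contraction argument.
\item $s_0$ and $T$ are chosen last, depending on $\delta$.
\end{itemize}

\end{document}
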